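\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\IN{\mathbb N}
\def\IZ{\mathbb Z}
\def\IQ{\mathbb Q}
\def\IR{\mathbb R}
\def\IP{\mathbb P}
\def\an{\mathrm{an}}
\def\st{\operatorname{st}}
\def\ma{\mathcal}
\def\one{\mathbf 1}
\newcommand{\head}[1]{\par\vspace{0.5cm}{\bf #1}\par\nopagebreak\vspace{0.1cm}}
\newcommand{\pf}{\par\vspace{0.1cm}{\bf Proof:}\par\nopagebreak\vspace{0.1cm}}
\newcommand{\step}[1]{\par\vspace{0.2cm}{\bf Step #1:}}
\newcommand{\done}{\hfill$\Box$\par}
\begin{document}

\begin{center}
{\bf\Large Lebesgue measure on o-minimal fields: existence in the plane and a paradoxical decomposition of the cube by translations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.7cm}\noindent{\footnotesize{\bf Abstract.}
We determine the dimensions in which every o-minimal field carries a Lebesgue measure, meaning a finitely additive, translation invariant measure on the bounded definable sets that has values in an ordered group and is positive on boxes. These are the dimensions one and two. In the plane the measure can be chosen invariant under all affine maps of determinant $\pm1$, and every such measure on a reduct extends. In dimension three we construct an o-minimal expansion of the field of Puiseux series in which the unit cube can be cut into finitely many definable pieces that, after translations, fit disjointly into the cube and leave a box uncovered. We also show that translation invariance is the only obstruction to the transformation formula: a Lebesgue measure in dimension $2n+1$ induces one in dimension $n$ that is invariant under all definable diffeomorphisms with Jacobian $\pm1$.}

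\section*{Introduction}

Differential calculus is available on every o-minimal expansion of a real closed field. We ask whether the same is true of Lebesgue measure.

Kaiser [12, 13] has constructed a Lebesgue measure and integration theory for semialgebraic and globally subanalytic sets over non-archimedean fields. For a model $R$ of the theory $T_\an$ whose value group has finite archimedean rank $\ell$, its values lie in the ordered polynomial ring $R[X_1,\ldots,X_\ell]$. The measure is additive, monotone and translation invariant, and it gives every box its naive volume, even an infinitesimal box. The construction lifts volume functions from the reals. This method cannot cover all o-minimal fields, since Hrushovski and Peterzil [10], using a structure of Lipshitz and Robinson [15], have shown that an o-minimal field may satisfy a sentence that fails in every expansion of the real field.

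The measures known on arbitrary o-minimal fields are much coarser. That of Berarducci and Otero [2] is real valued and vanishes on infinitesimal boxes. That of Ma\v{r}\'ikov\'a and Shiota [16] is positive on such boxes, but has values in a semiring in which the sum of two infinitesimal volumes is their maximum.

We keep only the most basic properties from [13]. By a Lebesgue measure we mean a finitely additive and translation invariant map from the bounded definable subsets of $R^n$ to some ordered abelian group that is positive on sets with interior and zero on the others. Our main result settles the existence problem:
\begin{center}
{\it Every o-minimal field has a Lebesgue measure in dimension $n$\\ if and only if $n\leq 2$.}
\end{center}

In the plane we prove an extension theorem (Theorem 2.6). For any group of affine maps of determinant $\pm1$, every invariant measure extends to every o-minimal expansion. In particular Kaiser's measure extends to all o-minimal expansions of his models, with full affine invariance. The proof sorts boundary curves by their affine curvature. Two curves whose affine curvatures lie in disjoint intervals can be separated by finitely many conic arcs, and the remaining strips can be stacked until their non-algebraic sides cancel.

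In space the whole need not be greater than the part (Theorem 5.2). We construct an o-minimal structure on the field of Puiseux series in which a definable piecewise translation maps the unit cube injectively into itself and misses a box. For arbitrary subsets of $\IR^n$ the situation is the opposite one: translations never produce a paradox, whereas the area preserving affine maps of the plane do (Banach [1], von Neumann [17]).

The paradox has two ingredients. The first is a definable function whose total increment differs by an infinitesimal from the value its derivative predicts. The second is that, with one extra dimension, translations imitate shears up to an arbitrarily small error. The latter holds in every o-minimal field, and it also shows that translation invariance implies the transformation formula (Theorem 3.5).

Several of the ideas have predecessors. Curved boundaries were paired off in dissection problems by Dubins, Hirsch and Karush [6], and sliding cylinders along their axes is classical in the dissection theory of polyhedra (see Hadwiger [9]). Generic functions were brought into o-minimality by Grigoriev [8] and Le Gal [14]. Derivations compatible with analytic functions were used by Wilkie [19], and functions modified at a cut by Rennet [18]. The o-minimality of our structure rests on Gabrielov's theorem [7].

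Section 1 fixes the notions and recalls the facts we cite. Section 2 treats the plane. In Section 3 we imitate shears and derive the transformation formula. The structure on the Puiseux series is built in Section 4, and the cube is decomposed in Section 5.

\vspace{0.3cm}\hrule\vspace{0.3cm}
{\footnotesize{\itshape 2020 Mathematics Subject Classification:} 03C64, 03H05, 12J15, 26E30, 28B15, 52B45

{\itshape Keywords and phrases:} O-minimal field, non-archimedean Lebesgue measure, equidecomposition, affine curvature, Puiseux series}

\section{Preliminaries}

\subsection{Notations}

An {\bf o-minimal field} $\ma R$ is an o-minimal expansion of a real closed field $R$. Definable means definable with parameters. We use freely the basic results in [4], in particular $C^m$-cell decomposition, dimension theory and definable choice.

A subset of $R^n$ is {\bf bounded} if it lies in $[-r,r]^n$ for some $r\in R$; here $r$ may be infinitely large. A {\bf box} is a product $B$ of intervals $[a_i,b_i[$ with $a_i<b_i$, and $|B|:=\prod(b_i-a_i)$ is its naive volume. We set $I:=[0,1[$. The characteristic function of $A$ is $\one_A$.

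By $\ma C_n$ we denote the additive group generated by the characteristic functions of the bounded definable subsets of $R^n$.

\subsection{Measures and translations}

\head{1.1 Definition}
A {\bf measure} on $\ma R$ in dimension $n$ is a finitely additive map $\mu$ from the bounded definable subsets of $R^n$ to a totally ordered abelian group such that $\mu(A)>0$ if $\dim A=n$ and $\mu(A)=0$ otherwise. It is a {\bf Lebesgue measure} if it is translation invariant. We extend measures additively to $\ma C_n$.

\head{1.2 Example}
Suppose that $\ma R$ is elementarily equivalent to a structure on $\IR$, as is every pure real closed field. Then $\ma R$ embeds elementarily into an ultrapower of that structure. The ultrapower of the usual Lebesgue measure gives a measure on $\ma R$ that is invariant under all affine maps of determinant $\pm1$ and extends the naive volume. The measures of [12, 13] have the same properties and a much smaller range.

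\head{1.3 Lemma}
{\it Let $\mu$ be a Lebesgue measure with values in $\Gamma$. There is an embedding of ordered groups $R\hookrightarrow\Gamma$ under which $\mu(B)=|B|$ for every box $B$.}
\pf
It suffices to show that boxes of equal naive volume have equal measure. We use Euclid's argument. Let $a,a',\lambda>0$. Up to segments, the triangle $0\leq y\leq\lambda x$, $x\leq a+a'$, consists of two similar triangles with bases $a$ and $a'$ and a rectangle with sides $a'$ and $\lambda a$. It also consists of translates of the same two triangles and a rectangle with sides $a$ and $\lambda a'$. Taking products with a box, we see that two edges of a box may be changed without changing its measure as long as their product is kept.
\done

\head{1.4 Definition}
For $f,g\in\ma C_n$ we write $f\sim g$ if $f-g$ is a finite sum of functions $u(\cdot-v)-u$ with $u\in\ma C_n$ and $v\in R^n$. We write $f\preceq g$ if $g-f\sim h$ for some $h\in\ma C_n$ with $h\geq0$ everywhere.

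\vspace{0.2cm}
Both relations are transitive and compatible with addition.

\head{1.5 Lemma}
{\it Assume that $\one_B\preceq0$ for some box $B\subset R^n$. Then $I^n$ has a finite partition into definable sets that have pairwise disjoint translates whose union lies in $I^n$ and misses a box contained in $I^n$.}
\pf
There are bounded definable sets $A_1,\ldots,A_m$ and vectors $v_i$ with
$$\one_B+\sum_i\one_{A_i+v_i}\leq\sum_i\one_{A_i}.$$
Choose $w_i$ such that the sets $A_i+w_i$ are pairwise disjoint, and let $C$ be their union. For $y\in R^n$ the set $K(y):=\{i\mid y\in A_i+v_i\}$ has at most as many elements as $L(y):=\{j\mid y\in A_j\}$, and it has fewer if $y\in B$. If $i$ is the $k$-th element of $K(y)$ and $j$ is the $k$-th element of $L(y)$, we send $y-v_i+w_i$ to $y+w_j$.

This defines an injection $C\to C$ that is a translation on each of finitely many definable pieces. Its image misses $y+w_{\max L(y)}\in C$ for all $y\in B$, hence a set of dimension $n$. Extend the injection by the identity to a cube containing $C$ and rescale.
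\done

\subsection{Restricted analytic functions and Puiseux series}

Let $\IP:=\bigcup_{d\geq1}\IR((t^{1/d}))$, with $t$ positive and infinitesimal. Let $\ma O$ be the ring of series without negative exponents and let $\st:\ma O\to\IR$ give the constant term. A real analytic function $F:\IR\to\IR$ extends to $\ma O$ by Taylor expansion at $\st x$.

\head{1.6 Fact {\rm (see [5, Section 2])}}
{\it With the restricted analytic functions interpreted by Taylor expansion, $\IP$ is an elementary extension of the o-minimal structure $\IR_\an$.}

\head{1.7 Fact {\rm (Gabrielov [7])}}
{\it Let $\ma F$ be a family of restrictions of real analytic functions to compact intervals, extended by $0$, that is closed under differentiation. Then every set definable in $(\IR,+,\cdot,<,\ma F)$ is definable in this structure by an existential formula with parameters.}

\vspace{0.2cm}
Applied to definable families, this gives the same conclusion in every elementary extension.

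\subsection{General assumption}

In Sections 2 and 3, $\ma R$ is an arbitrary o-minimal field. Nothing is assumed about its theory or its value group.

\section{Lebesgue measure in the plane}

Let $\ma R_0$ be a reduct of $\ma R$ that still expands the ordered field. Objects definable in $\ma R_0$ are called {\bf old}. Let $G$ be a group of affine maps of $R^2$ of determinant $1$. It acts on functions by $gf:=f\circ g^{-1}$.

In this section we identify functions that agree outside a set of dimension at most one. Let $\ma C$ be the resulting quotient of $\ma C_2$ and let $\ma C^0$ be the subgroup given by the old functions. We write $f>0$ if $f\geq0$ and $f\neq0$ in $\ma C$. Let $N$ be the subgroup generated by the elements $gu-u$ with $g\in G$ and $u\in\ma C$. Define $N^0$ in the same way with $u\in\ma C^0$.

An {\bf arc} is an oriented, bounded, definable $C^4$-submanifold of $R^2$ that is definably diffeomorphic to an open interval. It has an initial and a final limit point, and the oriented segment joining them is its {\bf chord}. A {\bf chain} is a finite integral combination of arcs. Two chains are identified if they have the same oriented multiplicity outside a finite set. A chain is old if it is a combination of old arcs, and it is a {\bf cycle} if its initial and final points cancel. For $f\in\ma C$ let $\partial f$ be the chain whose multiplicity is the value of $f$ on the left minus its value on the right.

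\head{2.1 Remark}
{\it The map $\partial$ is a $G$-equivariant isomorphism from $\ma C$ onto the group of cycles. Moreover, $f$ is old if and only if $\partial f$ is old.}
\pf
The boundary of a cell is a cycle. Given a cycle $c$, let $f(x,y)$ be the signed number of crossings of $c$ with the vertical ray below $(x,y)$. Then $c-\partial f$ is a cycle carried by finitely many vertical lines, and so it is zero. This construction inverts $\partial$, and both maps preserve oldness.
\done

\vspace{0.3cm}
The {\bf affine curvature} of a graph $y=\varphi(x)$ with $\varphi''\neq0$ is
$$\kappa_\varphi:=-\tfrac12\big(|\varphi''|^{-2/3}\big)''.$$
It is invariant under affine maps of determinant $1$ (see [3, Chapter 1]). This is a semialgebraic statement about $4$-jets, so it holds over $R$. Thus $\kappa$ is a continuous function on every arc whose euclidean curvature does not vanish. We call such an arc a {\bf spiral} if $\kappa$ is strictly monotone along it. Spirals are always oriented so that they turn left. The group $G$ maps spirals to spirals and preserves this orientation.

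\head{2.2 Remark}
\begin{itemize}
\item[(1)] Let $q$ be a polynomial of degree at most $2$ that is positive on an interval. Then $q^{-3/2}$ has a semialgebraic second antiderivative. Indeed, $D:=q'^2-2qq''$ is constant and $(\sqrt q)''=-\frac D4q^{-3/2}$. If $D=0$ then $q^{-3/2}$ is constant or a multiple of some $(x-x_0)^{-3}$.
\item[(2)] By (1), arcs of constant affine curvature are semialgebraic. Every bounded definable set of dimension at most one is a finite disjoint union of points, segments, such arcs and spirals.
\item[(3)] By o-minimality, a definable subset of an old set of dimension at most one is old. The same holds with semialgebraic in place of old.
\end{itemize}

\head{2.3 Lemma}
{\it Let $\varphi\leq\psi$ be definable $C^4$-functions on an open interval. Assume one of the following.
\begin{itemize}
\item[(a)] $\varphi''\psi''\leq0$ everywhere.
\item[(b)] $\varphi''\psi''>0$ everywhere, and some constant $c$ lies everywhere between $\kappa_\varphi$ and $\kappa_\psi$.
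\end{itemize}
Then there is a semialgebraic function $s$ with $\varphi\leq s\leq\psi$ outside a finite set.}
\pf
``Between'' refers to weak inequalities in either order, and we ignore finite sets.

\vspace{0.2cm}
{\bf Claim:} Let $\alpha,\beta,W$ be definable, with $W'$ between $\alpha'$ and $\beta'$. Then $W+C$ lies between $\alpha$ and $\beta$ for some definable piecewise constant $C$.

\vspace{0.1cm}
After subdividing we may assume that the functions are $C^1$, that $\alpha\leq\beta$, and that $\alpha-W$ and $\beta-W$ are weakly monotone in opposite senses. Given $x_1,x_2$, one of the points $x=\min(x_1,x_2)$ and $x=\max(x_1,x_2)$ satisfies
$$(\alpha-W)(x_1)\leq(\alpha-W)(x)\leq(\beta-W)(x)\leq(\beta-W)(x_2).$$
So $C:=\sup(\alpha-W)$ proves the claim.

\vspace{0.2cm}
In case (a), $0$ lies between $\varphi''$ and $\psi''$. Two applications of the claim give a piecewise linear $s$.

In case (b), two applications, starting from the constant $-2c$, give a piecewise polynomial $q$ of degree at most $2$ between $|\varphi''|^{-2/3}$ and $|\psi''|^{-2/3}$. Then $q$ is positive, and $q^{-3/2}$ or $-q^{-3/2}$ lies between $\varphi''$ and $\psi''$. Two more applications and Remark 2.2(1) give $s$.
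\done

\vspace{0.3cm}
The next lemma handles a single affine map.

\head{2.4 Lemma}
{\it Let $f\in\ma C^0$, $g\in G$ and $u\in\ma C$ with $f+gu-u>0$. Then there is $u_0\in\ma C^0$ with $f+gu_0-u_0>0$.}
\pf
We first find a non-constant polynomial $r$ with $r\circ g=r$. Let $A$ be the linear part of $g$. If $1$ is not an eigenvalue of $A$, take the fixed point of $g$ as the origin. Then $r(z):=\det(z,Az)$ works unless $A=-\mathrm{id}$, in which case we take the square of a coordinate. If $1$ is an eigenvalue, then $g(x,y)=(x+\alpha,y+\beta x+\gamma)$ in suitable coordinates. Take $r:=x$ if $\alpha=0$. Otherwise take $r:=y-Q(x)$, where $Q$ is a polynomial with $Q(x+\alpha)-Q(x)=\beta x+\gamma$.

The level sets $L_c:=\{r=c\}$ are $g$-invariant and have dimension at most one. Fix representatives of $f$ and $u$, the first one old. By Remark 2.2(3) each restriction $u|_{L_c}$ is semialgebraic, and this remains true in elementary extensions. By compactness there is one semialgebraic family $(w_b)_b$ of functions on $R^2$ such that each $u|_{L_c}$ equals some $w_b|_{L_c}$. We may assume that all $w_b$ have values in a fixed finite subset of $\IZ$ and vanish outside a fixed box.

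The set where $f+gu-u$ is negative has dimension at most one, and the set where it is positive has dimension two. Hence there is an open interval $J$ such that for all but finitely many $c$ some $b$ satisfies:
\begin{itemize}
\item[(i)] $f+gw_b-w_b$ is negative at only finitely many points of $L_c$;
\item[(ii)] if $c\in J$, it is positive at infinitely many points of $L_c$.
\end{itemize}
These conditions on $(c,b)$ are old. By definable choice in $\ma R_0$ they are satisfied by an old function $b(c)$, which we define arbitrarily at the exceptional $c$. Set $u_0(z):=w_{b(r(z))}(z)$. By (i) we have $f+gu_0-u_0\geq0$ in $\ma C$, and by (ii) this element is not zero.
\done

\head{2.5 Proposition}
{\it Let $f\in\ma C$ and $f_0\in\ma C^0$ with $f-f_0\in N$.
\begin{itemize}
\item[(1)] If $f=0$ then $f_0\in N^0$.
\item[(2)] If $f>0$ then there is $f_1\in\ma C^0$ with $f_1>0$ and $f-f_1\in N$.
\end{itemize}}
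\pf
Write
$$f=f_0+\sum_i(g_iu_i-u_i).\eqno(*)$$
In case (2) we also write $f$ as a sum of characteristic functions of open cells $\{\varphi(x)<y<\psi(x)\}$. We arrange that each graph of such a $\varphi$ or $\psi$ is a segment, an arc of constant affine curvature or a spiral.

\step1 {\it Sorting the spirals.}
Let $E$ be a closed and bounded definable set of dimension at most one that contains these graphs and carries all the chains $\partial u_i$ and $\partial(g_iu_i)$. Partition $E$ as in Remark 2.2(2), such that each of the graphs is a union of parts and each of the chains has constant multiplicity along each part.

For each spiral $e$ of the partition, $\kappa(e)$ is an open interval. Let $\Lambda\subset R$ be the finite set of the finite endpoints of these intervals, and let $K_1,\ldots,K_m$ be the open intervals into which $\Lambda$ divides $R$. Cut the spirals at the points where $\kappa\in\Lambda$. We obtain a finite set $\ma E$ of pairwise disjoint spirals, each mapped by $\kappa$ bijectively onto some $K_j$.

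Every spiral $e\subset E$ with $\kappa(e)=K_j$ belongs to $\ma E$. To see this let $z\in e$. Each of the two half-branches of $e$ at $z$ lies in a member of $\ma E$. This member contains $z$, since otherwise $z$ would be one of its limit points and $\kappa(z)$ would be in $\Lambda$. So a neighbourhood of $z$ in $e$ lies in one member of $\ma E$. By definable connectedness all of $e$ does, and comparing the images under $\kappa$ gives equality.

Call a member of $\ma E$ {\bf new} if it is not old. By the preceding paragraph, $g_i$ maps each new spiral occurring in $\partial u_i$ to a new spiral. Let $Z$ be the group of chains generated by the old arcs and the new spirals. It contains the boundaries of all functions in $(*)$. By Remark 2.2(3) no non-trivial combination of new spirals is old. Hence a chain in $Z$ has a well-defined coefficient at each new spiral.

\step2 {\it Proof of (1).}
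Replacing each new spiral by its chord gives a homomorphism from $Z$ to the old chains that fixes old chains and preserves cycles. By Remark 2.1 it assigns to each $u$ with $\partial u\in Z$ an element $u^\flat\in\ma C^0$. Affine maps preserve chords, so $(g_iu_i)^\flat=g_iu_i^\flat$. If $f=0$ then $(*)$ gives $f_0=-\sum_i(g_iu_i^\flat-u_i^\flat)\in N^0$.

\step3 {\it Cutting $f$ into tiles.}
From now on $f>0$. A {\bf tile} is an element $b>0$ of $\ma C$ such that
$$\partial b=e-e'+(\mbox{an old chain}),$$
where each of $e,e'$ is a new spiral or $0$. We show that the characteristic function of each of our cells $D=\{\varphi<y<\psi\}$ is a sum of tiles. Parts of dimension less than two are discarded.

Suppose that one of the two graphs is semialgebraic or that $\varphi''\psi''\leq0$. Then a semialgebraic $s$ lies between $\varphi$ and $\psi$, trivially or by Lemma 2.3(a). Cut $D$ along the graph of $s$. Then cut the lower half by vertical lines through the ends of the members of $\ma E$ on the graph of $\varphi$, and treat the upper half likewise. The resulting parts are tiles.

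Otherwise both graphs are spirals and $\varphi''\psi''>0$. Let $e_j^-$ and $e_j^+$ be the portions of the lower and the upper graph on which $\kappa\in K_j$. Each is empty or belongs to $\ma E$. Cut $D$ into slices by vertical lines through all their ends. Consider a slice with bottom in $e_j^-$ and top in $e_k^+$. If $j=k$, give it the label $j$. If $j\neq k$, Lemma 2.3(b) applies with some $c\in\Lambda$. Cut the slice along the resulting semialgebraic graph, and give the lower part the label $j$ and the upper part the label $k$. Let $b_j$ be the characteristic function of the union of the parts with label $j$. All cuts are semialgebraic and the two graphs turn in the same sense. Hence
$$\partial b_j=\pm(e_j^--e_j^+)+(\mbox{an old chain}),$$
and $b_j$ is zero or a tile.

\step4 {\it Stacking the tiles.}
Call two new spirals congruent if an element of $G$ maps one onto the other, and let $0$ form a class of its own. Form a directed multigraph whose vertices are these classes. Each tile of $f$ gives an edge from the class of $e'$ to the class of $e$.

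By $(*)$ and Step 1, the coefficients of $\partial f$ over any class of new spirals add up to zero. So indegree equals outdegree at these vertices, and therefore also at the vertex $0$. Consequently the edges can be partitioned into closed walks.

Let $b_1,\ldots,b_k$ be the tiles of such a walk, with $\partial b_l=e_l-e_l'$ modulo old chains, and put $e'_{k+1}:=e'_1$. Starting from $h_1:=\mathrm{id}$, choose $h_2,\ldots,h_{k+1}\in G$ with $h_{l+1}e'_{l+1}=h_le_l$. Set $g:=h_{k+1}$ and $F:=\sum_{l=1}^kh_lb_l$. Then $F>0$, $F\equiv\sum_lb_l$ modulo $N$, and
$$\partial F=ge_1'-e_1'+(\mbox{an old chain}).$$
Let $u\in\ma C$ be such that $\partial u$ is $e_1'$ minus its chord, with $u=0$ if $e'_1=0$. By Remark 2.1, $F-(gu-u)$ is old. By Lemma 2.4, $F$ is congruent modulo $N$ to a positive element of $\ma C^0$. Summing over the walks gives $f_1$.
\done

\head{2.6 Theorem}
{\it Let $\widetilde G$ be a group of affine maps of $R^2$ of determinant $\pm1$. Let $\mu_0$ be a $\widetilde G$-invariant measure on $\ma R_0$ in dimension $2$ with values in $\Gamma_0$. Then $\mu_0$ extends to a $\widetilde G$-invariant measure on $\ma R$ with values in an ordered extension of $\Gamma_0$.}
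\pf
Let $G$ be the subgroup of elements of determinant $1$. Consider the subgroup
$$M:=\big\{(-\mu_0(f_0),f)\;\big\vert\;f_0\in\ma C^0,\ f\in\ma C,\ f-f_0\in N\big\}$$
of $\Gamma_0\oplus\ma C$, and the subsemigroup $P$ of all pairs $(\gamma,f)\neq(0,0)$ with $\gamma\geq0$ and $f\geq0$.

These two sets are disjoint. Indeed, let $(-\mu_0(f_0),f)\in M$ with $f\geq0$. If $f=0$ then $\mu_0(f_0)=0$ by Proposition 2.5(1). If $f>0$, take $f_1$ from Proposition 2.5(2). Then $f_1-f_0\in N^0$ by Proposition 2.5(1), so $\mu_0(f_0)=\mu_0(f_1)>0$.

Hence the image of $P$ in the $\IQ$-vector space $\Gamma:=((\Gamma_0\oplus\ma C)/M)\otimes\IQ$ is a semigroup not containing $0$. By Zorn's lemma, $\Gamma$ has a total ordering in which this image is positive. Then $\Gamma_0$ embeds into $\Gamma$, and the class $\mu'(A)$ of $(0,\one_A)$ defines a $G$-invariant measure extending $\mu_0$. If $\widetilde G\neq G$, pick $\rho\in\widetilde G\setminus G$ and replace $\mu'$ by $A\mapsto\frac12(\mu'(A)+\mu'(\rho A))$.
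\done

\vspace{0.3cm}
Together with Example 1.2 we obtain the following.

\head{2.7 Corollary}
{\it Every o-minimal field has a Lebesgue measure in dimension $2$ that extends the naive area and is invariant under all affine maps of determinant $\pm1$. If the field expands a model of $T_\an$ whose value group has finite archimedean rank, the measure can be chosen to extend any of the measures of [13, Construction 5.1].}

\section{Shears and the transformation formula}

For $\alpha,\beta,y\in R$ we set
$$\chi(\alpha,\beta;y):=\one_{y\geq\alpha}-\one_{y\geq\beta}.$$
This is the signed characteristic function of the interval from $\alpha$ to $\beta$. Let $S\subset R^m$ be bounded and definable. For bounded definable functions $\varphi,\psi$ on $S$ we define $\langle\varphi,\psi\rangle\in\ma C_{m+2}$ by
$$\langle\varphi,\psi\rangle(x,y,z):=\chi(\varphi(x),\psi(x);y)\,\one_I(z).$$
Here and in Proposition 3.2 all functions are zero for $x\notin S$.

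\head{3.1 Remark}
Let $v\in R^n$ and $\delta>0$. Let $b:R^n\to\IZ$ be definable with finite image and $b(\cdot+v)=b$. Let $l_1,l_2$ be definable with $l_i(\cdot+v)=l_i+\delta$, and assume that $u:=b\,(\one_{l_1\geq0}-\one_{l_2\geq0})$ has bounded support. Then
$$b\,\one_{0\leq l_1<\delta}-b\,\one_{0\leq l_2<\delta}=u-u(\cdot-v)\sim0.$$
We refer to this as {\bf sliding} along $v$.

\head{3.2 Proposition}
{\it Let $\varphi,\psi$ be bounded definable functions on $S$. For every $\delta\in R_{>0}$ we have}
$$\pm\big(\langle\varphi,\varphi+\psi\rangle-\langle0,\psi\rangle\big)\preceq2\cdot\one_{S\times[0,\delta[\times I}.$$
\pf
Rescaling $z$ preserves $\preceq$, so we may replace the last factor $I$ by $[0,\delta[$ on both sides. For bounded definable functions $\alpha,\beta$ on $S$ we consider a straight prism, an oblique prism and a tube:
\begin{align*}
P_\alpha&:=\chi(\alpha,\alpha+\psi;y)\,\chi(\alpha,\alpha+\delta;z),\\
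Q_\alpha&:=\chi(z,z+\psi;y)\,\chi(\alpha,\alpha+\delta;z),\\
T_{\beta,\alpha}&:=\chi(\beta,\beta+\delta;y)\,\chi(\alpha,\alpha+\delta;z).
\end{align*}
Sliding along $(0,0,\delta)$ gives $P_\varphi\sim\chi(\varphi,\varphi+\psi;y)\,\chi(0,\delta;z)$. So we have to show that $\pm(P_\varphi-P_0)\preceq2T_{0,0}$.

The first factor of $Q_\alpha$ depends only on $x$ and $y-z$. Hence sliding along $(0,\delta,\delta)$ gives $Q_\varphi\sim Q_0$. Sliding along $(0,\delta,0)$ and $(0,0,\delta)$ gives $T_{\beta,\alpha}\sim T_{0,0}$. Finally,
$$P_\alpha-Q_\alpha=\big(\chi(\alpha,z;y)-\chi(\alpha+\psi,z+\psi;y)\big)\,\chi(\alpha,\alpha+\delta;z)$$
lies pointwise between $-T_{\alpha+\psi,\alpha}$ and $T_{\alpha,\alpha}$. Thus $\pm(P_\alpha-Q_\alpha)\preceq T_{0,0}$. Apply this to $\alpha=\varphi$ and to $\alpha=0$.
\done

\vspace{0.3cm}
Let $\nu$ be a Lebesgue measure in dimension $m+1$ with values in $\Gamma$. By Lemma 1.3 we view $R$ as a subgroup of $\Gamma$. Let $\Delta$ be the convex subgroup of all $\gamma$ with $|\gamma|<\varepsilon$ for every $\varepsilon\in R_{>0}$. Then
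$$\bar\nu(A):=\nu(A\times I)+\Delta\in\Gamma/\Delta$$
is a Lebesgue measure in dimension $m$. An element of $\Gamma/\Delta$ that is at most every $\varepsilon\in R_{>0}$ is at most $0$.

A {\bf shear} is a map $R^m\to R^m$ that adds to one coordinate a bounded definable function of the other coordinates.

\head{3.3 Corollary}
{\it The measure $\bar\nu$ is invariant under shears and under $\mathrm{SL}_m(R)$.}
\pf
By symmetry we may assume that the shear changes the last coordinate. By Proposition 3.2 and the definition of $\Delta$, an open cell $\{\alpha<y<\beta\}$ and its image both have the same measure as $\{0<y<\beta-\alpha\}$. The group $\mathrm{SL}_m(R)$ is generated by elementary transvections, and on a bounded set each of them agrees with a shear.
\done

\head{3.4 Lemma}
{\it Let $U\subset R^k$ be a bounded open cell, where $k\leq m$. Let $B\subset R^{m-k}$ be a box and let $\varepsilon\in R_{>0}$. There is a definable set $A\subset U$, closed in $R^k$, with $\bar\nu((U\setminus A)\times B)<\varepsilon$.}
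\pf
We use induction on $k$, the case $k=0$ being trivial. Let $U=\{x\in U',\alpha<y<\beta\}$ with $|\alpha|,|\beta|<r$. Choose $A'\subset U'$ for the box $[-r,r[\times B$ and for $\varepsilon/2$. Put $A:=\{x\in A',\alpha+\delta\leq y\leq\beta-\delta\}$. The part of $U\setminus A$ above $A'$ lies in two strips of height $\delta$. By Corollary 3.3 they contribute less than $\varepsilon/2$ if $\delta$ is small.
\done

\head{3.5 Theorem}
{\it Let $\nu$ be a Lebesgue measure on $\ma R$ in dimension $2n+1$. Then $\mu(A):=\bar\nu(A\times I^n)$ is a Lebesgue measure in dimension $n$, and $\mu(U)=\mu(V)$ for every definable $C^1$-diffeomorphism $g:U\to V$ of bounded open sets with $|\det Dg|=1$.}
\pf
By symmetry it suffices to show $\mu(U)\leq\mu(V)$. Every element of $\mathrm{SL}_n(R)$ is a product of a bounded number of elementary transvections. By definable choice and cell decomposition we may therefore assume that $U$ is an open cell and that $\rho\,Dg=E_1\cdots E_k$. Here $\rho$ is the identity or a coordinate reflection, and each $E_i$ is an elementary transvection whose off-diagonal entry has a fixed position and is a continuous definable function on $U$. By Lemma 3.4 it suffices to show $\mu(A)\leq\mu(V)$ for closed definable $A\subset U$.

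Fix a closed and bounded definable neighbourhood of $g(A)$ in $V$. For small $\delta>0$ it contains $y:=g(x)+\delta w$ for all $(x,w)\in A\times I^n$. Put $\xi:=(g^{-1}(y)-x)/\delta$ and consider the maps
$$(x,w)\mapsto(x/\delta,\delta w)\mapsto(x/\delta,y)\mapsto(-\xi,y)\mapsto(y,\xi)\mapsto\big(y,\rho\,Dg(g^{-1}(y))\,\xi\big).$$
The first and the fourth belong to $\mathrm{SL}_{2n}(R)$. On the sets in question the other three are compositions of shears. By Corollary 3.3 the image of $A\times I^n$ has measure $\mu(A)$.

We have $\xi=(g^{-1}(y)-g^{-1}(y-\delta w))/\delta$. By uniform continuity of $D(g^{-1})$ on the chosen neighbourhood, the last component tends to $\rho w$ uniformly as $\delta\to0$. So, given $\varepsilon\in R_{>0}$, for small $\delta$ the image lies in a translate of $V\times[0,1+\varepsilon[^n$. If $B$ is a box containing $V$, we get
$$\mu(A)\leq\mu(V)+|B|\big((1+\varepsilon)^n-1\big).$$
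Since $\varepsilon$ is arbitrary, $\mu(A)\leq\mu(V)$.
\done

\section{An o-minimal structure on the field of Puiseux series}

We start with a periodic analytic function that is generic enough for its values to be shifted by field automorphisms without affecting its derivatives. Periodic means of period $1$, and $\delta_{m0}$ is the Kronecker symbol.

\head{4.1 Proposition}
{\it There is a periodic real analytic function $H:\IR\to\IR$ with the following property. For every periodic function $k:\IR\to\IZ$ there is a derivation $D$ of the field $\IR$ such that for all $x\in\IR$ and $m\geq0$}
$$D\big(H^{(m)}(x)\big)=H^{(m+1)}(x)\,Dx+\delta_{m0}\,k(x).$$
\pf
{\bf Step 1:} Let $\ma B$ be the Banach space of the real valued functions $\sum_{j\in\IZ}c_je^{2\pi ijx}$ with $\sum_j|c_j|e^{|j|}<\infty$. They are analytic. Let $U_r\subset\IR^r$ be the open set of tuples whose entries are distinct modulo $\IZ$. For $H\in\ma B$ and $M\geq0$ consider
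$$j_H:U_r\to\IR^{r(M+2)},\quad x\mapsto\big(x_i,H(x_i),\ldots,H^{(M)}(x_i)\big)_{i\leq r}.$$
Let $\mathfrak p$ be a prime ideal of the polynomial ring over $\IQ$ in $r(M+2)$ variables. Let $V_{\mathfrak p}$ be the set of its real zeros at which the differentials of the elements of $\mathfrak p$ span a space of dimension the height of $\mathfrak p$. This is a possibly empty submanifold, and these spans are its conormal spaces.

We choose $H$ such that $j_H$ is transversal to $V_{\mathfrak p}$ for all $r,M,\mathfrak p$. Baire's theorem allows this. Indeed, exhaust $U_r$ and $V_{\mathfrak p}$ by countably many compact sets $K$ and $L$. Transversality at all points of $K\cap j_H^{-1}(L)$ is an open condition on $H$. It is also dense. By Hermite interpolation, $(x,Q)\mapsto j_{H+Q}(x)$ is a submersion when $Q$ ranges over the trigonometric polynomials of a sufficiently large fixed degree. So by Sard's theorem $j_{H+Q}$ is transversal to $V_{\mathfrak p}$ for almost all $Q$.

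\step2 We show that the K\"ahler differentials
$$\omega_m(x):=d\big(H^{(m)}(x)\big)-H^{(m+1)}(x)\,dx\in\Omega_{\IR/\IQ}\qquad(m\geq0,\ 0\leq x<1)$$
are linearly independent over $\IR$. Suppose that $\sum c_{im}\omega_m(x_i)=0$, with distinct $x_1,\ldots,x_r$ and $m\leq M$. Let $y:=j_H(x_1,\ldots,x_r)$ and let $\mathfrak p$ be the ideal of $y$ over $\IQ$. In characteristic zero, $\IR\otimes_{\IQ(y)}\Omega_{\IQ(y)/\IQ}$ embeds into $\Omega_{\IR/\IQ}$, and its dimension is the transcendence degree of $\IQ(y)$. Hence $y\in V_{\mathfrak p}$, and the linear relations among the differentials of the coordinates of $y$ are exactly the conormal vectors of $V_{\mathfrak p}$ at $y$.

Denoting the coordinates by $X_i,Y_{im}$, we conclude that the covector
$$\sum c_{im}\big(dY_{im}-H^{(m+1)}(x_i)\,dX_i\big)$$
vanishes on the tangent space of $V_{\mathfrak p}$. It also vanishes on the image of the differential of $j_H$. By transversality it is zero, so all $c_{im}$ are zero.

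Now choose a linear form on $\Omega_{\IR/\IQ}$ that maps each $\omega_m(x)$ to $\delta_{m0}k(x)$, and let $D$ be its composition with $d$. Since $D(x+1)=Dx$, the formula holds for all real $x$.
\done

\vspace{0.3cm}
We fix such a function $H$ and extend it and its derivatives to $\ma O$.

\head{4.2 Proposition}
{\it For every periodic $k:\IR\to\IZ$ there is an automorphism $\sigma$ of the ordered field $\IP$ such that for all $x\in\ma O$ and $m\geq0$ we have $\st\sigma(x)=\st x$ and}
$$\sigma\big(H^{(m)}(x)\big)=H^{(m)}(\sigma(x))+\delta_{m0}\,k(\st x)\,t.$$
\pf
Take $D$ from Proposition 4.1 and apply it coefficientwise to Puiseux series. Differentiating the Taylor expansion at $\st x$ gives
$$D\big(H^{(m)}(x)\big)=H^{(m+1)}(x)\,Dx+\delta_{m0}\,k(\st x)\qquad(x\in\ma O).$$
The series $\sigma:=\sum_jt^jD^j/j!$ converges on each $\IR((t^{1/d}))$. It defines a field automorphism of $\IP$, with inverse $\sum_j(-t)^jD^j/j!$. It preserves leading terms, hence the ordering and $\st$.

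Let $x\in A:=\IR[[t^{1/d}]]$. The map $E:=\sum_js^jD^j/j!$ is a ring homomorphism $A\to A[[s]]$ that turns $D$ into $d/ds$. Put $X:=E(x)$ and
$$u_m:=E\big(H^{(m)}(x)\big)-\delta_{m0}\,k(\st x)\,s,\qquad v_m:=\sum_{j\geq0}H^{(m+j)}(x)\frac{(X-x)^j}{j!}.$$
Since $E$ fixes the integer $k(\st x)$, we have $u_m'=u_{m+1}X'$. Also $v_m'=v_{m+1}X'$, and $u_m$ and $v_m$ agree at $s=0$. By induction on the order in $s$, simultaneously for all $m$, we get $u_m=v_m$. Substituting $s=t$ and using Taylor's formula gives the assertion.
\done

\head{4.3 Construction}
Let $a:=\sqrt2-1$ and $P(x):=H(x+a)-H(x)$. On the interval $[0,1]$ of $\IP$ define
$$p(x):=\left\{\begin{array}{ll}P(x),&\mbox{if }\st x=0,\\ P(x)+t,&\mbox{if }\st x>0.\end{array}\right.$$
For $m\geq1$ let $h_m$ be the restriction of $H^{(m)}$ to $[0,2]$. Extend these functions by $0$ and set
$$\ma P:=(\IP,+,\cdot,<,p,h_1,h_2,\ldots).$$
The functions $H$ and $P$ themselves are not part of the language. The next theorem implies that $\ma P$ cannot locate the jump of $p$.

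\head{4.4 Theorem}
{\it The structure $\ma P$ is o-minimal.}
\pf
Call a structure {\bf good} if it is o-minimal and each of its definable sets is existentially definable with parameters.

\step1 Let $J=\,]\alpha,\beta[$ with rational $0<\alpha<\beta<1$. Let $p_J$ and $P_J$ be the restrictions of $p$ and $P$ to $[0,\alpha]\cup[\beta,1]$, extended by $0$. Let $\ma P_J$ and $\ma S_J$ be obtained from $\ma P$ by replacing $p$ with $p_J$ and $P_J$, respectively. We show that $\ma P_J$ is good.

The structure $\ma S_J$ is good by Facts 1.6 and 1.7, because the derivatives of $P$ on $[0,1]$ are given by the terms $h_m(x+a)-h_m(x)$.

Choose a real number $c\in J$ and let $\eta:\IR\to\IZ$ be the characteristic function of $]0,c]+\IZ$. Since $a$ is irrational, translation by $a$ has no finite orbit on $\IR/\IZ$. Working orbit by orbit, we find a periodic $k:\IR\to\IZ$ with
$$k(x+a)-k(x)=\eta(x).$$
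Take $\sigma$ from Proposition 4.2. It fixes the algebraic numbers $a,\alpha,\beta$. So it commutes with every $h_m$, and
$$\sigma(P(x))=P(\sigma(x))+\eta(\st x)\,t.$$
The right hand side is $p(\sigma(x))$ for $x\in[0,\alpha]$ and $p(\sigma(x))-t$ for $x\in[\beta,1]$. Hence $\sigma$ is an isomorphism from $\ma S_J$ onto
$$(\IP,+,\cdot,<,p_J-t\one_{[\beta,1]},h_1,h_2,\ldots).$$
This structure has the same definable and the same existentially definable sets as $\ma P_J$. So $\ma P_J$ is good.

\step2 Let $X$ be existentially definable in $\ma P$. After introducing variables for subterms, $X$ is defined by a formula
$$\exists z\,\Big(\theta(x,z)\wedge\bigwedge_{i=1}^rp(z_i)=z_{r+i}\Big),$$
where $\theta$ is quantifier free and does not contain $p$. Choose $r+1$ pairwise disjoint intervals $J_0,\ldots,J_r$ as in Step 1. Let $X_l$ be defined by the same formula with the additional condition $z_1,\ldots,z_r\notin J_l$. Any $r$ points miss one of the intervals, so
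$$X=X_0\cup\ldots\cup X_r.$$
The set $X_l$ is definable in $\ma P_{J_l}$. By Step 1 its complement is existentially definable in $\ma P_{J_l}$, and hence in $\ma P$. Therefore the complement of $X$ is existentially definable in $\ma P$.

By induction on formulas, every set definable in $\ma P$ is existentially definable. By the displayed equation it is then a finite union of sets each of which is definable in an o-minimal structure $\ma P_J$. For subsets of $\IP$ this is o-minimality.
\done

\section{Lebesgue measure in space}

We work in $\ma P$ and set $\delta:=t^2$.

\head{5.1 Lemma}
{\it There are periodic functions $\varphi,\psi:\ma O\to\IP$, bounded and definable on $I$, such that for all $x\in I$}
$$\varphi(x)+\psi(x)+t/2\leq\varphi(x+a)+\psi(x+\delta).$$
\pf
Let $q$ be the periodic extension of the function $p(x)-tx$ from $I$ to $\ma O$. On each fibre of $\st$ the function $q(x)-P(x)+tx$ is constant. This is clear away from the integers. Infinitesimally close to $1$ its value is $t$ on both sides, and the other integers follow by periodicity. Since $\st(x+\delta)=\st x$, Taylor expansion gives
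$$\frac{q(x+\delta)-q(x)}{\delta}\in P'(x)-t+\delta\ma O.$$
So this quotient is at most $H'(x+a)-H'(x)-t/2$. Take $\varphi:=H'$ and $\psi:=-q/\delta$.
\done

\head{5.2 Theorem}
{\it In the o-minimal field $\ma P$ there are a partition of the cube $I^3$ into definable sets $A_1,\ldots,A_k$ and vectors $v_1,\ldots,v_k\in\IP^3$ such that the sets $A_i+v_i$ are pairwise disjoint, lie in $I^3$ and leave a box in $I^3$ uncovered.}
\pf
We use Section 3 with $S=I$. Write $[f]:=\langle0,f\rangle\in\ma C_3$ for a bounded definable function $f$ on $I$, and let $T:=[\delta]$ be the characteristic function of the box $I\times[0,\delta[\times I$. The following rules hold.
\begin{itemize}
\item[(a)] If $f\leq g$ then $[f]\leq[g]$ pointwise.
\item[(b)] We have $\pm([f+g]-[f]-[g])\preceq2T$. This is Proposition 3.2, because $[f+g]-[f]=\langle f,f+g\rangle$.
\item[(c)] If $f$ is periodic and $0<b<1$ then $[f(\cdot+b)]\sim[f]$. To see this, cut $[f]$ at $x=b$ and exchange the two parts.
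\end{itemize}
With Lemma 5.1 we obtain
\begin{align*}
[\varphi]+[\psi]+[t/2]&\preceq[\varphi+\psi+t/2]+4T\\
&\preceq[\varphi(\cdot+a)+\psi(\cdot+\delta)]+4T\\
&\preceq[\varphi]+[\psi]+6T.
\end{align*}
Hence $[t/2]\preceq6T$. Since $7\delta<t/2$, we also have $7T\preceq[t/2]$. Therefore $T\preceq0$, and Lemma 1.5 gives the decomposition.
\done

\head{5.3 Theorem}
{\it Let $n\geq1$. The following are equivalent.
\begin{itemize}
\item[(i)] Every o-minimal field has a Lebesgue measure in dimension $n$.
\item[(ii)] Every o-minimal field has a measure in dimension $n$ that extends the naive volume and is invariant under all affine maps of determinant $\pm1$.
\item[(iii)] $n\leq2$.
\end{itemize}}
\pf
(iii) $\Rightarrow$ (ii): For $n=1$ take the total length. For $n=2$ this is Corollary 2.7.

\vspace{0.2cm}
(ii) $\Rightarrow$ (i): This is clear.

\vspace{0.2cm}
(i) $\Rightarrow$ (iii): Let $n\geq3$ and let $\mu$ be a Lebesgue measure on $\ma P$ in dimension $n$. Multiplying the pieces in Theorem 5.2 by $I^{n-3}$ gives $\mu(I^n)+\mu(B)\leq\mu(I^n)$ for some box $B$. This contradicts $\mu(B)>0$.
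\done

\head{5.4 Final remark}
\begin{itemize}
\item[(1)] The measures of Corollary 2.7 need not come from an integral. By Lemma 5.1, on $\ma P$ there is no additive and translation invariant integral for bounded definable functions of one variable with bounded support that is monotone and gives a positive value to $(t/2)\one_I$.
\item[(2)] Theorem 5.2 is a first order statement about $k$ ternary relations. It is false for all subsets of $\IR^3$, measurable or not, since Lebesgue measure has a finitely additive and translation invariant extension to all subsets [17]. So $\ma P$ is another o-minimal field that is not elementarily equivalent to a structure on the reals (compare [10]).
\item[(3)] Hrushovski, Peterzil and Pillay [11, Section 5] study invariant measures with values in $\IR_{\geq0}\cup\{\infty\}$, normalized at one given set. Such measures may vanish on boxes and may be infinite on bounded sets, so Theorem 5.2 does not exclude them.
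\item[(4)] By the proof of Theorem 4.4, every set definable in $\ma P$ is a finite union of images of globally subanalytic sets under field automorphisms of $\IP$. But $\ma P$ does not expand the $T_\an$-model $\IP$, since $p-P$ would define the infinitesimals in $[0,1]$. Thus we have shown that the semialgebraic measure of [12] on $\IP^3$ fails to extend to some o-minimal expansion. We do not know whether the same happens for the globally subanalytic measure of [13].
\end{itemize}

\vspace{1cm}
\noindent{\footnotesize\centerline{\bf References}
\begin{itemize}
\item[(1)] S. Banach: Sur le probl\`eme de la mesure. {\it Fund. Math.} {\bf 4} (1923), 7-33.
\item[(2)] A. Berarducci and M. Otero: An additive measure in o-minimal expansions of fields. {\it Q. J. Math.} {\bf 55} (2004), 411-419.
\item[(3)] W. Blaschke: Vorlesungen \"uber Differentialgeometrie II. Affine Differentialgeometrie. Springer, 1923.
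\item[(4)] L. van den Dries: Tame topology and o-minimal structures. Cambridge University Press, 1998.
\item[(5)] L. van den Dries, A. Macintyre and D. Marker: The elementary theory of restricted analytic fields with exponentiation. {\it Ann. Math.} {\bf 140} (1994), 183-205.
\item[(6)] L. Dubins, M. Hirsch and J. Karush: Scissor congruence. {\it Israel J. Math.} {\bf 1} (1963), 239-247.
\item[(7)] A. Gabrielov: Complements of subanalytic sets and existential formulas for analytic functions. {\it Invent. Math.} {\bf 125} (1996), 1-12.
\item[(8)] A. Grigoriev: On o-minimality of extensions of $\IR$ by restricted generic smooth functions. arXiv:math/0506109 (2005).
\item[(9)] H. Hadwiger: Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie. Springer, 1957.
\item[(10)] E. Hrushovski and Y. Peterzil: A question of van den Dries and a theorem of Lipshitz and Robinson; not everything is standard. {\it J. Symbolic Logic} {\bf 72} (2007), 119-122.
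\item[(11)] E. Hrushovski, Y. Peterzil and A. Pillay: Groups, measures, and the NIP. {\it J. Amer. Math. Soc.} {\bf 21} (2008), 563-596.
\item[(12)] T. Kaiser: Lebesgue measure and integration theory on non-archimedean real closed fields with archimedean value group. {\it Proc. Lond. Math. Soc.} {\bf 116} (2018), 209-247.
\item[(13)] T. Kaiser: Logarithms, constructible functions and integration on non-archimedean models of the theory of the real field with restricted analytic functions with value group of finite archimedean rank. arXiv preprint, first version 2018.
\item[(14)] O. Le Gal: A generic condition implying o-minimality for restricted $C^\infty$-functions. {\it Ann. Fac. Sci. Toulouse Math.} {\bf 19} (2010), 479-492.
\item[(15)] L. Lipshitz and Z. Robinson: Overconvergent real closed quantifier elimination. {\it Bull. London Math. Soc.} {\bf 38} (2006), 897-906.
\item[(16)] J. Ma\v{r}\'ikov\'a and M. Shiota: Measuring definable sets in o-minimal fields. {\it Israel J. Math.} {\bf 209} (2015), 687-714.
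\item[(17)] J. von Neumann: Zur allgemeinen Theorie des Ma{\ss}es. {\it Fund. Math.} {\bf 13} (1929), 73-116.
\item[(18)] A. Rennet: The non-axiomatizability of o-minimality. {\it J. Symbolic Logic} {\bf 79} (2014), 54-59.
\item[(19)] A. J. Wilkie: Some local definability theory for holomorphic functions. In: Model theory with applications to algebra and analysis, Vol. 1. Cambridge University Press, 2008.
\end{itemize}}

\end{document}
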